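\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sol}[1]{[\![#1]\!]}
\newcommand{\src}[1]{\la\!\la#1\ra\!\ra}

\begin{document}

\title[3D Couette flow in a Diophantine box]{Stabilization by a Diophantine period box: the exponent $2/3$ in the transition threshold problem for 3D Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Navier--Stokes equations near Couette flow, with viscosity $\nu$ and periodic conditions in the horizontal plane. When one period is parallel to the flow, the transition threshold in Sobolev spaces is known to be $\nu$. We show that this value is a property of the box. For almost every period lattice and every $\gamma>2/3$, perturbations of size $\nu^\gamma$ in a high Sobolev norm give global solutions that stay close to Couette flow and return to it. Some exponent $\gamma<1$ is admissible if and only if the direction of the flow is Diophantine with respect to the lattice. The number $2/3$ is sharp in the following sense: for $\gamma<2/3$, a force smaller than any prescribed power of $\nu$ can make the profile of the solution large in $H^8$. The Diophantine condition replaces the lift-up effect by a fixed loss of derivatives, which a two-tier argument then absorbs.
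\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Result}

\subsection{Physical background and motivation}
Plane Couette flow is spectrally stable at every Reynolds number, yet in experiments it becomes turbulent. The accepted explanation is that its basin of attraction shrinks as the viscosity $\nu$ tends to zero. The \emph{transition threshold problem} of Trefethen, Trefethen, Reddy and Driscoll \cite{TTRD} asks for the smallest $\gamma$ such that perturbations of size $\nu^\gamma$ are harmless.

In three dimensions the main obstruction is the lift-up effect \cite{EP}. A roll of amplitude $\varepsilon$ that is constant along the flow produces a streak of amplitude $\varepsilon/\nu$, which forces $\gamma\ge1$. Such rolls exist in a periodic box only if the streamlines close up. Boxes in which they need not close are used in computations. Examples are the tilted domains of \cite{BT} and the shifted periodic conditions of \cite{MMM}, which were introduced to prevent streaks from locking in place. We study the threshold problem in an arbitrary periodic box.

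\subsection{Equilibrium state and the stability problem}
Let $\Gamma\subset\R^2$ be a lattice and $\Gamma^*$ the lattice of its wave vectors. After scaling, $|k|\ge1$ for all $k\in\Gamma^*\setminus\{0\}$. We write $(x,y)$ for a point of $\Omega=(\R^2/\Gamma)\times\R$. For a unit vector $\omega\in\R^2$, identified with $(\omega,0)\in\R^3$, Couette flow is the steady solution $y\omega$ of the Navier--Stokes equations in $\Omega$. We call $\omega$ \emph{Diophantine} if for some $c>0$ and $\tau\ge1$
\begin{equation}\label{dio}
|\omega\cdot k|\ge c|k|^{-\tau}\qquad\text{for all }k\in\Gamma^*\setminus\{0\}.
\end{equation}
For example, take $\omega=(1,0)$ and the periods $(2\pi,2\pi\sigma)$ and $(0,2\pi)$. Then $\omega\cdot k=m-\sigma n$ with $m,n\in\mathbb Z$. The usual box is $\sigma=0$, and \eqref{dio} holds with $\tau=2$ for almost every shift $\sigma$.

\subsection{Perturbation formulation}
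The perturbation $u=(u_h,u_3)$ of Couette flow solves
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_tu+y\,\omega\cdot\nabla_xu+u_3\,\omega+\nabla p-\nu\Delta u=-u\cdot\nabla u+g,\\
&\Dv u=0,\qquad u|_{t=0}=u_0 .
\end{aligned}\right.
\end{equation}
The force $g$ is zero except in Theorem \ref{thm3}. Initial data are always real and divergence free. We write $\bar u$ for the average of $u$ in $x$ and $u_{\ne}=u-\bar u$. The \emph{profile} of $u$ is $u^\sharp(t,x,y)=u(t,x+ty\omega,y)$.

\subsection{Main difficulties}
First, the numbers $\omega\cdot k$ accumulate at zero. There are thus modes arbitrarily close to rolls, and neither inviscid damping nor enhanced dissipation is uniform in $k$.

Second, one horizontal component of the velocity has no inviscid damping, so $\partial_yu$ grows like $t$ up to the mixing time $\nu^{-1/3}$. The linear flow can amplify a force by another factor $t$. Over a time interval of length $\nu^{-1/3}$, a direct estimate therefore loses $\nu^{-1}$ and gives $\gamma=1$ again.

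Third, the mean flow $\bar u$ survives until time $\nu^{-1}$. It turns the direction of the shear and so destroys \eqref{dio} at high frequencies.

\subsection{Stabilizing effect of the Diophantine condition}
The starting point is the idea behind the theorem of Qiao, Wu, Xu and Zhai \cite{QWXZ} on damped ideal magnetohydrodynamics (MHD). There the damping of the density and of the magnetic field acts only through $\omega\cdot\nabla$, where $\omega$ is the background magnetic field. A Diophantine condition turns it into damping of all modes with a fixed loss of derivatives. The loss is absorbed by coupling the decay of a low norm with a bound on a high norm. The Diophantine condition was used for MHD earlier by Chen, Zhang and Zhou \cite{CZZ}, and the two-tier method is due to Guo and Tice \cite{GT}. See \cite{QSWX,LLWX} for subsequent work on MHD.

We use this idea with no magnetic field, giving the role of $\omega$ to the direction of the shear. For the linearization of \eqref{NS}, the streak produced by a mode $k$ is the time integral of its vertical velocity. This integral is of order $|\omega\cdot k|^{-1}$, uniformly in $\nu$. Under \eqref{dio} the lift-up effect therefore costs finitely many derivatives instead of a factor $\nu^{-1}$.

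\subsection{Related mathematical results}
Consider first a box with one period parallel to the flow. Bedrossian, Germain and Masmoudi obtained $\gamma=1$ in Gevrey classes \cite{BGM1} and $\gamma=3/2$ in Sobolev spaces \cite{BGM0}. Wei and Zhang \cite{WZ} reached $\gamma=1$ in $H^2$, and Chen, Wei and Zhang \cite{CWZ} did so in a channel with no-slip walls. This is the value predicted by Chapman \cite{Ch}. The exponent $2/3$ appears in \cite{BGM2}, where Gevrey perturbations of size $\varepsilon\le\nu^{2/3+\delta}$ are followed up to times of order $1/\varepsilon$ and shown to approach growing streaks. In two dimensions there is no lift-up effect, and $\gamma=1/3$ is admissible \cite{MZ}.

Lift-up can also be suppressed by adding a physical mechanism. Liss \cite{Li} used a magnetic field with a Diophantine direction and obtained $\gamma=1$ for MHD. In its use of arithmetic, his is the closest earlier work on Couette flow. Coti Zelati, Del Zotto and Widmayer \cite{CDW} went below $1$ by means of stratification. We know of no earlier result with $\gamma<1$ for general Sobolev perturbations in the three-dimensional Navier--Stokes equations themselves, and of no earlier treatment of the threshold in a Diophantine box.

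\subsection{Main result}
Set
\[
\gamma_\tau=\max\Big\{\frac23,\ \frac{\tau+3}{\tau+6}\Big\}.
\]
Then $\gamma_\tau<1$ for every $\tau$, and $\gamma_\tau=2/3$ for $\tau\le3$.

\begin{theorem}\label{thm1}
Assume \eqref{dio} and $g=0$. Let $\gamma_\tau<\gamma<1$, $0<2\delta<\gamma-\frac23$ and $N=4+\tau+10\tau/\delta$. There are $\nu_0,C>0$ such that, if $0<\nu\le\nu_0$ and
\[
\varepsilon:=\|u_0\|_{H^N}\le\nu^\gamma,
\]
then \eqref{NS} has a unique global solution $u\in C([0,\infty);H^3)$. For all $t\ge0$,
\begin{gather}
\|u(t)\|_{L^2\cap L^\infty}+\nu^{\frac13+\delta}\|\nabla u(t)\|_{L^\infty}+\int_0^\infty\|u_3(t')\|_{L^\infty}\,dt'\le C\varepsilon,\label{b1}\\
\|u_{\ne}(t)\|_{L^2}\le C\varepsilon\big(e^{-\nu^{1/3+\delta}t}+\nu^6e^{-\nu t/8}\big).\label{b2}
\end{gather}
Moreover $\|u(t)\|_{L^2}\to0$ as $t\to\infty$.
\end{theorem}

In particular $\|\nabla u\|_{L^\infty}\le C\nu^{1/3}$ for all time. Without \eqref{dio}, no exponent below $1$ keeps the gradient small.

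\begin{theorem}\label{thm2}
Suppose that $\omega$ is not Diophantine and $g=0$. There is $c_*>0$ with the following property. For every $\gamma<1$ and every $N$ there are arbitrarily small $\nu$ and smooth data with $\|u_0\|_{H^N}\le\nu^\gamma$ whose solution satisfies $\sup_t\|\nabla u(t)\|_{L^\infty}\ge c_*$.
\end{theorem}

The third theorem shows that $2/3$ is the exact threshold for the profile during the mixing phase, when negligible forces are allowed.

\begin{theorem}\label{thm3}
\textup{(a)} Assume \eqref{dio}. There are $c_0,C>0$ such that, if $\nu$ is small, $\|u_0\|_{H^{\tau+9}}\le c_0\nu^{2/3}$ and $\|g\|_{L^1_tH^8}\le\nu^4$, then the solution exists on $[0,\nu^{-1/3}]$ and satisfies $\|u^\sharp(t)\|_{H^8}\le C\nu^{2/3}$ there.

\textup{(b)} Let $\omega$ be arbitrary and $\gamma<2/3$. For all $N,M$ and all sufficiently small $\nu$ there is a smooth solution of \eqref{NS} on an interval $[0,t_*]$, $t_*\le\nu^{-1/3}$, with
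\[
\|u_0\|_{H^N}\le\nu^\gamma,\qquad\|g\|_{L^1_tH^N}\le\nu^M,\qquad\|u^\sharp(t_*)\|_{H^8}\ge1 .
\]
\end{theorem}

\begin{remark}
By Theorems \ref{thm1} and \ref{thm2}, the threshold exponent for smallness of $\nabla u$ is below $1$ in some Sobolev space exactly when $\omega$ is Diophantine. For almost every shift $\sigma$, however small, it is at most $2/3$.
\end{remark}

\begin{remark}
We do not prove that $\nabla u$ can become large for $\gamma<2/3$, and we do not remove the force from Theorem \ref{thm3}(b). We also do not know whether $\gamma_\tau$ is optimal for $\tau>3$. Domains with walls are not considered.
\end{remark}

\subsection{Strategy of the proof}
The first step treats $0\le t\le T=\nu^{-1/3-\delta}$. We take norms in time separately for each Fourier mode of the profile, in the manner of Chemin and Lerner \cite{CL}. The linear flow amplifies only one component of a force. For the force $u\cdot\nabla u$, every large term in that component contains a factor $u_3$, which is integrable in time. The resulting bilinear estimate loses $T^2$ instead of $T^3$.

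The second step is the two-tier argument. Modes with $|k|\le\nu^{-\delta/\tau}$ decay exponentially by \eqref{dio}, and the others are small because a high norm is bounded. Hence $u_{\ne}(T)$ is smaller than a large power of $\nu$.

The third step treats $t\ge T$. The solution is then so close to a parallel flow that a polynomial bound for the linearized evolution is enough.

Theorem \ref{thm2} follows from a scaling argument. Theorem \ref{thm3}(b) uses a chain of echoes carried by an exact wave. Such chains were studied in two dimensions by Deng and Masmoudi \cite{DM} and by Deng and Zillinger \cite{DZ}. Here each echo gains a factor $\varepsilon t^2$. We add nonlinear corrections following Grenier \cite{Gr}.

\medskip\noind\textbf{Notations.}
We write $A\lesssim B$ for $A\le CB$ with $C$ independent of $\nu\in(0,1]$, of the time interval and of the data. Also $\la z\ra=(1+|z|^2)^{1/2}$, $\|\cdot\|$ is the $L^2$ norm, and $k^\perp$ is the rotation of $k$ by $\pi/2$.

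Section \ref{s2} describes the linear flow and Section \ref{s3} contains the estimates. The theorems are proved in Sections \ref{s4} and \ref{s5}.

\section{Preliminaries}\label{s2}

We use the standard local theory for \eqref{NS}: solutions in $C_tH^3$ are unique and continue as long as the $H^3$ norm stays bounded. The unbounded coefficient $y$ is harmless, since it is absent from the equation for $u^\sharp$.

Throughout, $\hat f(t,z)$ with $z=(k,\eta)\in\Gamma^*\times\R$ is the Fourier transform of the profile $f^\sharp$, normalized so that products become convolutions. Integration in $z$ includes summation in $k$. The operator $\nabla$ becomes multiplication by $i\xi$, where
\[
\xi=\xi(t)=(k,\xi_3),\qquad\xi_3=\eta-\kappa t,\qquad\kappa=\omega\cdot k .
\]
Note that $\xi$ is additive in $z$. Consider the linear system
\begin{equation}\label{lin}
\partial_tf+y\,\omega\cdot\nabla_xf+f_3\,\omega+\nabla p-\nu\Delta f=F,\qquad\Dv f=0 .
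\end{equation}
For $k\ne0$, the vectors
\[
e_P=|\xi|^{-1}\big(-\xi_3k/|k|,\ |k|\big),\qquad e_W=(k^\perp/|k|,\ 0)
\]
form an orthonormal basis of the plane orthogonal to $\xi$. Write $\hat f=Pe_P+We_W$, $F_P=e_P\cdot\hat F$ and $F_W=e_W\cdot\hat F$. Then $\hat f_3=|k|P/|\xi|$.

\begin{lemma}[Orr--Sommerfeld and Squire equations]
For $k\ne0$ put $Q=|\xi|^2\hat f_3=|k||\xi|P$ and $\alpha=\omega\cdot k^\perp/|k|$. Then
\begin{equation}\label{OS}
\begin{aligned}
(\partial_t+\nu|\xi|^2)Q&=|k|^2\hat F_3-\xi_3\,k\cdot\hat F_h=|k||\xi|F_P,\\
(\partial_t+\nu|\xi|^2)W&=-\alpha\hat f_3+F_W .
\end{aligned}
\end{equation}
For $k=0$ one has $\hat f_3=0$ and $(\partial_t+\nu\eta^2)\hat f_h=\hat F_h$.
\end{lemma}

\begin{proof}
Differentiating $\xi\cdot\hat f=0$ gives $\xi\cdot\partial_t\hat f=\kappa\hat f_3$, and hence $i|\xi|^2\hat p=\xi\cdot\hat F-2\kappa\hat f_3$. Insert this in the third component of \eqref{lin} and use $\partial_t|\xi|^2=-2\kappa\xi_3$. The pressure does not enter the other equations.
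\end{proof}

The viscous factor in \eqref{OS} is $E(t,s)=\exp\big(-\nu\int_s^t|\xi|^2\big)$.

\begin{lemma}
For $t\ge s$,
\begin{equation}\label{E1}
E(t,s)\le\exp\big(-\nu|k|^2(t-s)-\tfrac1{12}\nu\kappa^2(t-s)^3\big).
\end{equation}
If $0\le\lambda\le(\nu\kappa^2)^{1/3}$, then
\begin{equation}\label{E2}
E_\lambda(t,s):=e^{\lambda(t-s)}E(t,s)\lesssim\exp\Big(-\tfrac1{12}\nu(t-s)\big(|\xi(s)|^2+|\xi(t)|^2\big)\Big).
\end{equation}
Finally, for $k\ne0$,
\begin{equation}\label{orr}
\int_\R\frac{|k||\kappa|}{|\xi(t)|^2}\,dt\le\pi,\qquad\text{and under \eqref{dio}}\qquad\int_\R\frac{|k|}{|\xi(t)|^2}\,dt\lesssim|k|^\tau .
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{E1} and \eqref{orr} follow by direct integration. By \eqref{E1}, $E_\lambda\lesssim E^{1/2}$. Since $\xi$ is affine in time,
\[
\int_s^t|\xi|^2=\frac{t-s}3\big(|\xi(s)|^2+\xi(s)\cdot\xi(t)+|\xi(t)|^2\big)\ge\frac{t-s}6\big(|\xi(s)|^2+|\xi(t)|^2\big),
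\]
which gives \eqref{E2}.
\end{proof}

\section{A priori estimates}\label{s3}

Let $T\ge\nu^{-1/3}$ and $L(t,z)=\min\{T,\ T^2/|\xi(t)|\}$. For each frequency $z$ define
\begin{align*}
\sol f(z)&=\sup_{[0,T]}|\hat f|+\int_0^T\Big(|\hat f_3|+\frac{|\xi||\hat f_3|}{T}+\frac{|\xi||\hat f|}{T^2}\Big)dt,\\
\src F(z)&=\int_0^T\big(|\hat F|+L|F_P|\big)\,dt,
\end{align*}
with $F_P=0$ when $k=0$. Set $\|f\|_{X^m}=\|\la z\ra^m\sol f\|_{L^2_z}$ and $\|F\|_{Y^m}=\|\la z\ra^m\src F\|_{L^2_z}$. The Banach space $X^m$ consists of the divergence-free fields of finite norm for which $\hat f(\cdot,z)$ is continuous for almost every $z$. Their profiles belong to $C([0,T];H^m)$.

In the first estimate, derivatives are lost on the initial data but not on the force.

\begin{lemma}\label{Llin}
Assume \eqref{dio} and let $f$ solve \eqref{lin}. For every $z$ and every $0\le\lambda\le(\nu\kappa^2)^{1/3}$,
\[
\sol{e^{\lambda t}f}(z)\lesssim\la z\ra^{\tau+1}|\hat f(0,z)|+\src{e^{\lambda t}F}(z).
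\]
\end{lemma}

\begin{proof}
We absorb $e^{\lambda t}$ into $f$ and $F$, which replaces $E$ by $E_\lambda$. Let $k\ne0$. By \eqref{OS},
\[
P(t)=G(t,0)P(0)+\int_0^tG(t,s)F_P(s)\,ds,
\]
where
\begin{equation}\label{G}
G(t,s)=\frac{|\xi(s)|}{|\xi(t)|}E_\lambda(t,s)\le\Big(1+\frac{|\kappa|(t-s)}{|\xi(t)|}\Big)E_\lambda(t,s).
\end{equation}
Put $\ell=\min\{T,\ T^3/|\xi(s)|^2\}$. Since $\nu^{-1}\le T^3$, \eqref{E2} gives $(t-s)E_\lambda\lesssim\ell$ and $\int_s^TE_\lambda\,dt\lesssim\ell$. Treating $|\xi(s)|\le T$ and $|\xi(s)|\ge T$ separately, we find $\ell\le L(s)$ and $|\xi(s)|\ell\le TL(s)$. With $|\kappa|\le|k|\le|\xi|$ and the first part of \eqref{orr}, this yields
\[
\sup_tG\lesssim1+L(s),\qquad\int_s^T\frac{|k|}{|\xi(t)|}G\,dt\lesssim L(s),\qquad\int_s^T|\xi(t)|G\,dt\lesssim TL(s).
\]
For the initial data we use instead $G(t,0)\lesssim|z|/|\xi(t)|$ and the second part of \eqref{orr}. The same three quantities are then bounded by constant multiples of $|z|$, $|z|^{\tau+1}$ and $T|z|$. Hence
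\[
\sup|P|+\int_0^T|\hat f_3|\,dt+\frac1T\int_0^T|\xi||P|\,dt\lesssim\la z\ra^{\tau+1}|\hat f(0)|+\src F .
\]
As $|\hat f_3|\le|P|$, it remains to treat $W$. By \eqref{E2},
\[
E_\lambda\lesssim1,\qquad\int_s^T|\xi(t)|E_\lambda\,dt\lesssim\int_s^T\frac{dt}{\sqrt{\nu(t-s)}}\lesssim T^2 .
\]
The second equation in \eqref{OS} therefore gives
\[
\sup|W|+\frac1{T^2}\int_0^T|\xi||W|\,dt\lesssim|W(0)|+\int_0^T\big(|\hat f_3|+|\hat F|\big)\,dt .
\]
This last argument also covers $k=0$.
\end{proof}

The next lemma is the source of the exponent $2/3$.

\begin{lemma}\label{Lbil}
For $m\ge3$ and $a,b\in X^m$,
\[
\|a\cdot\nabla b\|_{Y^m}\lesssim T^2\|a\|_{X^m}\|b\|_{X^m}.
\]
\end{lemma}

\begin{proof}
The transform of $a\cdot\nabla b$ at $z$ is the integral, over $z'+z''=z$, of
\[
\Phi=i(\xi''\cdot\hat a)\,\hat b=i(\xi\cdot\hat a)\,\hat b,\qquad\hat a=\hat a(z'),\quad\hat b=\hat b(z'').
\]
The first expression gives $\int_0^T|\Phi|\,dt\le T^2\sol a(z')\sol b(z'')$. For $k\ne0$ the second gives
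\[
|e_P\cdot\Phi|\lesssim|\xi|\big(|\hat a_3||\hat b|+|\hat a||\hat b_3|\big)+\frac{|k\cdot\hat a_h|\,|k\cdot\hat b_h|}{|k|}.
\]
Incompressibility implies $k\cdot\hat b_h=k'\cdot\hat b_h-\xi_3''\hat b_3$. So the last term is at most $|\hat a|(|k'||\hat b|+|\xi''||\hat b_3|)$. By symmetry it is also at most $|\hat b|(|k''||\hat a|+|\xi'||\hat a_3|)$. Let $\mu=\min\{|k'|,|k''|\}$. From $L|\xi|\le T^2$ and $L\le T$ we obtain
\[
L|e_P\cdot\Phi|\lesssim T^2\big(|\hat a_3||\hat b|+|\hat a||\hat b_3|\big)+T\big(\mu|\hat a||\hat b|+|\xi'||\hat a_3||\hat b|+|\hat a||\xi''||\hat b_3|\big).
\]
The time integral of each term is at most $T^2(1+\mu)\sol a(z')\sol b(z'')$. Finally,
\[
\la z\ra^m(1+\mu)\lesssim\la z'\ra^m\la z''\ra+\la z'\ra\la z''\ra^m .
\]
Young's inequality completes the proof, because $\la z\ra^{-2}\in L^2_z$.
\end{proof}

\begin{lemma}[High norm]\label{Lhigh}
Assume \eqref{dio}, let $m\ge3$, and put $\varepsilon_1=\|u_0\|_{H^{m+\tau+1}}+\|g\|_{Y^m}$. There is $c_1>0$, independent of $\nu$ and $T$, such that if $T^2\varepsilon_1\le c_1$, then the solution of \eqref{NS} exists on $[0,T]$ and $\|u\|_{X^m}\lesssim\varepsilon_1$.
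\end{lemma}

\begin{proof}
Map $u$ to the solution of \eqref{lin} with data $u_0$ and force $g-u\cdot\nabla u$. By Lemma \ref{Llin} with $\lambda=0$ and Lemma \ref{Lbil}, this map is a contraction on a ball of radius $C\varepsilon_1$ in $X^m$.
\end{proof}

For the rest of this section we assume the hypotheses of Theorem \ref{thm1}, take $\nu$ small, and set
\[
T=\nu^{-\frac13-\delta},\qquad m=N-\tau-1=3+10\tau/\delta .
\]
Then $T^2\varepsilon\le\nu^{\gamma-2/3-2\delta}\to0$, so Lemma \ref{Lhigh} gives
\begin{equation}\label{high}
\|u\|_{X^m}\lesssim\varepsilon .
\end{equation}

\begin{lemma}[Decay of a low norm]\label{Llow}
Let $\lambda=10\,T^{-1}\log(1/\nu)$. Then $\|e^{\lambda t}u_{\ne}\|_{X^3}\lesssim\varepsilon$. In particular,
\begin{equation}\label{atT}
\|u_{\ne}(T)\|_{H^3}\lesssim\nu^8\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
Let $K=\nu^{-\delta/\tau}$. For $0<|k|\le K$, \eqref{dio} gives $(\nu\kappa^2)^{1/3}\gtrsim\nu^{1/3+2\delta/3}$, which exceeds $\lambda$ for small $\nu$. On these modes we apply Lemmas \ref{Llin} and \ref{Lbil}. We use
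\[
(u\cdot\nabla u)_{\ne}=(u_{\ne}\cdot\nabla u+\bar u\cdot\nabla u_{\ne})_{\ne}
\]
and put the weight on the factor $u_{\ne}$. On the modes $|k|>K$ we use $e^{\lambda t}\le\nu^{-10}=K^{m-3}$. Altogether,
\[
\|e^{\lambda t}u_{\ne}\|_{X^3}\lesssim\varepsilon+T^2\|u\|_{X^3}\|e^{\lambda t}u_{\ne}\|_{X^3}+\|u\|_{X^m}.
\]
By \eqref{high} the middle term can be absorbed. For \eqref{atT}, use $|\xi(T)|\lesssim T|z|$ and $T^3\le\nu^{-2}$.
\end{proof}

For $t\ge T$ let $b(t)=e^{\nu(t-T)\partial_y^2}\bar u(T)$ and $V=y\omega+b$. This is a horizontal parallel flow that solves the Navier--Stokes equations. By \eqref{high}, $\|b\|_{L^2\cap W^{4,\infty}}\lesssim\varepsilon$. The linearization about $V$ is
\begin{equation}\label{linV}
\partial_tf+V\cdot\nabla_xf+f_3\,\partial_yV+\nabla p=\nu\Delta f,\qquad\Dv f=0 .
\end{equation}

\begin{lemma}\label{Lpar}
If $f$ solves \eqref{linV} and $\bar f=0$, then for $t\ge s\ge T$,
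\[
\|f(t)\|\lesssim\nu^{-3/2}e^{-\nu(t-s)/4}\|f(s)\|.
\]
\end{lemma}

\begin{proof}
In this proof we take Fourier series in $x$ only, in the original variables. Fix $k\ne0$ and put $\Delta_k=\partial_y^2-|k|^2$, $q=\Delta_kf_3$ and $w=e_W\cdot f$. Eliminating the pressure gives
\begin{align*}
\partial_tq+i(\kappa y+k\cdot b)q-\nu\Delta_kq&=i(k\cdot\partial_y^2b)\,\Delta_k^{-1}q,\\
\partial_tw+i(\kappa y+k\cdot b)w-\nu\Delta_kw&=-(e_W\cdot\partial_yV)\,\Delta_k^{-1}q .
\end{align*}
We claim that
\begin{equation}\label{q}
\|q(t)\|\lesssim e^{-\nu(t-s)/2}\|q(s)\|.
\end{equation}
The energy estimate gives $\frac d{dt}\|q\|\le(C\nu^\gamma|k|^{-1}-\nu|k|^2)\|q\|$. This proves \eqref{q} when $|k|^3\ge2C\nu^{\gamma-1}$.

For the remaining $k$, regard both terms containing $b$ as a perturbation, of operator norm $O(\nu^\gamma|k|)$. By \eqref{E1}, the unperturbed propagator has norm at most $C\exp\big(-(\nu+(\nu\kappa^2)^{1/3})(t-s)\big)$. By \eqref{dio},
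\[
\frac{\nu^\gamma|k|}{(\nu\kappa^2)^{1/3}}\lesssim\nu^{\gamma-\frac13}|k|^{1+\frac{2\tau}3}\lesssim\nu^{\frac29(\gamma(\tau+6)-(\tau+3))}.
\]
This tends to zero because $\gamma>\gamma_\tau$. Duhamel's formula and Gronwall's inequality now give \eqref{q}.

The second equation gives $\frac d{dt}\|w\|\le-\nu\|w\|+C\|q\|/|k|^2$. By incompressibility, $\|f-we_W\|\le\|q\|/|k|^2$ and $\|q\|/|k|\le\|\nabla f\|$ on each mode. Summing over $k$, we obtain
\[
\|f(t)\|\lesssim(1+t-s)e^{-\nu(t-s)/2}\|f(s)\|_{H^1}\lesssim\nu^{-1}e^{-\nu(t-s)/4}\|f(s)\|_{H^1}.
\]
Finally, $\frac d{dt}\|f\|^2+2\nu\|\nabla f\|^2\le C\|f\|^2$. This proves the lemma for $t\le s+1$. It also provides $s'\in[s,s+1]$ with $\|f(s')\|_{H^1}\lesssim\nu^{-1/2}\|f(s)\|$, and for $t\ge s+1$ we apply the previous bound from time $s'$.
\end{proof}

\section{The proof of Theorem \ref{thm1}}\label{s4}

\begin{proof}[Proof of Theorem \ref{thm1}]
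On $[0,T]$, \eqref{high} gives $\int\la z\ra\sol u\,dz\lesssim\varepsilon$. Since $|\xi|\lesssim T|z|$, this proves the part of \eqref{b1} that concerns $[0,T]$. Lemma \ref{Llow} proves \eqref{b2} there.

For $t\ge T$ put $r=u-b$. It solves \eqref{linV} with the force $-r\cdot\nabla r$, and $\bar r(T)=0$. By \eqref{atT}, $\rho:=\|r(T)\|_{H^3}\lesssim\nu^8\varepsilon$. We work on the largest interval $[T,T')$ on which the solution exists and
\begin{equation}\label{boot}
\|r(t)\|_{H^3}\le\nu^4 .
\end{equation}
Let $h=e^{\nu(t-T)/8}$, $D=\|h\nabla r_{\ne}\|_{L^2_tL^2}$ and $\mathcal N=(r\cdot\nabla r)_{\ne}$. Since $\bar r\cdot\nabla\bar r=0$ and $\|r_{\ne}\|\le\|\nabla r_{\ne}\|$, \eqref{boot} gives $\|h\mathcal N\|_{L^2_tL^2}\lesssim\nu^4D$. Lemma \ref{Lpar} and Young's inequality in time yield
\[
\|hr_{\ne}\|_{L^2_tL^2}\lesssim\nu^{-2}\rho+\nu^{-5/2}\cdot\nu^4D .
\]
Now multiply the energy inequality
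\[
\frac d{dt}\|r_{\ne}\|^2+2\nu\|\nabla r_{\ne}\|^2\le C\|r_{\ne}\|^2+\|\mathcal N\|^2
\]
by $h^2$ and integrate. We find $\sup_th^2\|r_{\ne}\|^2+\nu D^2\lesssim\nu^{-4}\rho^2+\nu^3D^2$, so
\begin{equation}\label{rne}
\sup_th\|r_{\ne}\|+\nu^{1/2}D\lesssim\nu^{-2}\rho .
\end{equation}
The mean $\bar r$ solves the heat equation, forced by the horizontal part of the mean of $-r_{\ne}\cdot\nabla r_{\ne}$. The $L^1_tL^2$ norm of this force is $O(\nu^4\nu^{-1/2}D)=O(\nu\rho)$. Hence $\sup_t\|r\|\lesssim\nu^{-2}\rho$.

Since $\partial_yV$ is bounded in $W^{3,\infty}$, the usual $H^3$ estimate and \eqref{boot} give
\[
\frac d{dt}\|r\|_{H^3}^2+2\nu\|\nabla r\|_{H^3}^2\le C\|r\|_{H^3}^2 .
\]
Splitting the frequencies at a large multiple of $\nu^{-1/2}$, we deduce $\frac d{dt}\|r\|^2_{H^3}+\|r\|_{H^3}^2\lesssim\nu^{-3}\|r\|^2$. Therefore
\begin{equation}\label{rH3}
\sup_t\|r\|_{H^3}\lesssim\nu^{-7/2}\rho\lesssim\nu^{9/2}\varepsilon .
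\end{equation}
This improves \eqref{boot} for small $\nu$, so $T'=\infty$.

As $\nu T\le1$, \eqref{rne} gives \eqref{b2} for $t\ge T$. The rest of \eqref{b1} follows from the bound on $b$, from \eqref{rH3}, and from
\[
\|u_3\|_{L^\infty}\lesssim\|r_{\ne}\|^{1/2}\|r\|_{H^3}^{1/2}\lesssim\nu^5\varepsilon\,e^{-\nu t/16}.
\]
Finally, $\bar u$ solves the heat equation on $\R$ with a force in $L^1_tL^2$, so it tends to zero in $L^2$.
\end{proof}

\section{The proofs of Theorems \ref{thm2} and \ref{thm3}}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $k\in\Gamma^*\setminus\{0\}$, $K=|k|$ and $e=k/K$. In the variables $s=\nu K^2t$, $X=k\cdot x$ and $Y=Ky$, we look for a solution
\[
u=\nu K\,(U_1e,\ U_2)+K^{-1}(we^\perp,\ 0).
\]
With $\vartheta=\kappa/(\nu K^3)$ and $\alpha=\omega\cdot e^\perp$, system \eqref{NS} reduces to the following system on $(\R/2\pi\mathbb Z)\times\R$:
\begin{align*}
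\partial_sU+\vartheta\big(Y\partial_XU+(U_2,0)\big)+U\cdot\nabla U+\nabla\Pi&=\Delta U,\qquad\Dv U=0,\\
\partial_sw+\vartheta Y\partial_Xw+U\cdot\nabla w&=\Delta w-\alpha U_2 .
\end{align*}
Take $w(0)=0$, and fix a smooth, compactly supported, divergence-free $U(0)$ with $\partial_XU_2=1$ at the origin. For $|\vartheta|\le1$, the solution is bounded in every Sobolev space on a fixed time interval, uniformly in $\vartheta$ and $\alpha$. Hence $\partial_Xw(s,0,0)=-\alpha s+O(s^2)$. Since $|\nabla u|\ge|\partial_Xw|$, we get $\sup_t\|\nabla u\|_{L^\infty}\ge c_*$ whenever $|\vartheta|\le1$ and $|\alpha|\ge1/2$.

The data satisfy $\|u_0\|_{H^N}\le C_N\nu K^{N+1}$. The right side equals $\nu^\gamma$ if we choose $\nu=(C_NK^{N+1})^{-1/(1-\gamma)}$. Because $\omega$ is not Diophantine, there are $k$ with $K$ arbitrarily large and $|\kappa|\le\min\{1/2,\ \nu K^3\}$. For these $k$ both conditions hold.
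\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}\textup{(a)}]
Take $T=\nu^{-1/3}$ and $m=8$ in Lemma \ref{Lhigh}. Since $L\le T$ and $\la z\ra\lesssim T\la\xi\ra$, Minkowski's inequality gives $\|g\|_{Y^8}\lesssim T^9\nu^4=\nu$. Hence $T^2\varepsilon_1\le c_1$ if $c_0$ and $\nu$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}\textup{(b)}]
Fix $0<\theta\le1/4$ and $0<\chi<1/3$ with $\chi(2-\theta)>\gamma$, and put
\[
R=\nu^{-\chi},\qquad\Theta=R^\theta,\qquad\varepsilon=\Theta R^{-2}=o(\nu^\gamma).
\]
Three large integers $n,r_0,m_0$ will be chosen at the end. Implied constants may depend on them, and $o(1)$ refers to $\nu\to0$.

\medskip\noindent\emph{Step 1: an exact wave.}
Choose $l\in\Gamma^*$ with $\beta:=-\omega\cdot l>0$. For $k_0\in\Gamma^*$ put $k_j=k_0+jl$ and $\kappa_j=\omega\cdot k_j=\kappa_0-j\beta$. Choose $k_0$ so that
\[
d:=k_0\cdot l^\perp\ne0,\qquad\kappa_n>|l| .
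\]
Let $\phi\in C_c^\infty(-1,1)$ be even and nonnegative, with integral $1$. Define a real field $a$, supported on the modes $\pm l$, by
\[
\hat a(t,\pm l,\zeta)=\varepsilon\phi(\zeta)E(t,0)\,(l^\perp,0),
\]
where $E$ is evaluated at $(\pm l,\zeta)$. Then $a_3=0$ and $a\cdot\nabla a=0$, so $a$ solves \eqref{NS} with $g=0$. We take $u_0=a(0)$, so that $\|u_0\|_{H^N}\lesssim\varepsilon$.

Let $J(t)=(\kappa_0-R/t)/\beta$. This function is increasing and equals $j$ at $t_j=R/\kappa_j$. Let $I$ be the interval on which $-1/2\le J\le n$, and let $t_*=t_n$. All corrections to $a$ will vanish before $I$.

We say that a field has \emph{type} $(p,j)$ if its transform is supported where $k=pk_0+jl$ and $\eta=pR+O(1)$. Only finitely many types will occur. For these, on $I$, we have $t\approx R$, $|\xi|\lesssim R$ and
\begin{equation}\label{xi3}
\xi_3=\beta t\,\big(j-pJ(t)\big)+O(1).
\end{equation}
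Also $E=1+o(1)$, since $\nu R^3\to0$.

\medskip\noindent\emph{Step 2: upper bounds for the linearization about $a$.}
Put $\mathcal Bf=-a\cdot\nabla f-f\cdot\nabla a$, and let $\mathcal GF$ be the solution of \eqref{lin} with zero data. For an interval $H\subset I$ set
\[
|f|_H=\sup_z\Big(\sup_H|\hat f|+\int_H|\hat f_3|\,dt\Big),\qquad|F|_H^*=\sup_z\int_H|\hat F|\,dt .
\]
Since $a$ is horizontal and $k=O(1)$, a factor $R$ enters $\mathcal Bf$ only through $f_3\partial_ya$. Hence
\begin{equation}\label{Bf}
|\mathcal Bf|_H^*\lesssim\varepsilon R|f|_H,\qquad|f\cdot\nabla f'|_H^*\lesssim R^2|f|_H|f'|_H .
\end{equation}
If $F$ vanishes before $H$, then \eqref{OS}, \eqref{orr} and \eqref{G} give
\begin{equation}\label{GF}
|\mathcal GF|_H\lesssim R|F|_H^*,\qquad\text{and}\qquad|\mathcal GF|_H\lesssim|F|^*_H\quad\text{if }|\xi|\approx R\text{ throughout }H .
\end{equation}

Fix $H=[s,t]$ and $p\ge0$; the case $p<0$ follows by complex conjugation. Let $H_j$ be the initial segment of $H$ on which $pJ\le j-1/2$. By \eqref{xi3}, $|\xi|\approx R$ on $H_j$ for type $(p,j)$, and on $H\setminus H_j$ for type $(p,j-1)$. For $f$ of type $(p,j)$, vanishing before $H$, put
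\[
\|f\|_*=|f|_H+R|f|_{H_j}.
\]
The field $\mathcal{GB}f$ is the sum of a \emph{forward step} $f^+$ of type $(p,j+1)$ and a \emph{backward step} $f^-$ of type $(p,j-1)$. By \eqref{Bf} and \eqref{GF},
\begin{equation}\label{fw}
\|f^+\|_*\lesssim\Theta|f|_H\le\Theta\|f\|_* .
\end{equation}
For the backward step, split the force between $H_j$ and $H\setminus H_j$. This gives $|f^-|_H\lesssim\varepsilon R^2|f|_{H_j}+\varepsilon R|f|_H$. Since $H_{j-1}\subset H_j$, we also have $|f^-|_{H_{j-1}}\lesssim\varepsilon R|f|_{H_j}$. Thus
\begin{equation}\label{bw}
\|f^-\|_*\lesssim\Theta R^{-1}\|f\|_* .
\end{equation}

The better bound \eqref{bw} also holds for $f^+$ in two cases. If $j\ge pJ(t)+1/2$, then $H_j=H$, and it follows from \eqref{fw}. If $j\le pJ(s)-3/2$, then $H_{j+1}$ is empty and $|\xi|\approx R$ on $H$ for type $(p,j+1)$, so it follows from \eqref{GF}. Call all other forward steps \emph{resonant}. They start from at most $A:=p(J(t)-J(s))+3$ values of $j$.

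Between two forward steps from the same $j$ there is a backward step to $j$. So if a sequence of $m$ steps contains $m'$ steps that are not resonant, it contains at most $A+m'$ resonant ones. In particular $m'\ge(m-A)/2$. The sequence multiplies $\|\cdot\|_*$ by at most $C\Theta^A(\Theta^2/R)^{m'}$, and $\Theta^2/R\le R^{-1/2}$. Moreover $\|\mathcal GF\|_*\lesssim R|F|_H^*$ by \eqref{GF}. We conclude that, for $F$ of type $(p,j)$ vanishing before $H$,
\begin{equation}\label{dyson}
|(\mathcal{GB})^m\mathcal GF|_H\lesssim R\,\Theta^A\,R^{-(m-A)_+/4}\,|F|_H^*,\qquad A=|p|(J(t)-J(s))+3 .
\end{equation}
Define $\mathcal KF=\sum_{m=0}^{m_0}(\mathcal{GB})^m\mathcal GF$. It solves the equation linearized about $a$ with force $F$, up to the error $-\mathcal B(\mathcal{GB})^{m_0}\mathcal GF$.

\medskip\noindent\emph{Step 3: the chain of echoes.}
Put $\sigma_j=R^{-7}\Theta^{j-n}$. Let $\psi\ge0$ be a smooth function of integral $1$, supported in the first unit of time of $I$. Let $g_0$ be the force of type $(1,0)$ with
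\[
\hat g_0=\frac{\sigma_0\,\psi(t)\,\phi(\eta-R)}{|k_0||\xi|}\,e_P ,\qquad\text{so that}\qquad|g_0|_I^*\lesssim\sigma_0/R .
\]
Let $f^j$ be the term of $\mathcal Kg_0$ obtained by $j$ forward steps and no backward step. Denote its variables in \eqref{OS} by $Q_j$, $W_j$ and $\alpha_j$, and put $v_j=Q_j/|\xi|^2$. By \eqref{fw}, $|f^j|_I\lesssim\sigma_j$. By \eqref{Bf}, the force that produces $f^j$ has $|\cdot|_I^*$ norm $O(\sigma_j/R)$. Then \eqref{OS} gives
\begin{equation}\label{QW}
|Q_j|\lesssim\sigma_j,\qquad W_j(t)=-\alpha_j\int_0^tv_j\,dt'+o(\sigma_j).
\end{equation}
Let $\phi_j$ be the $(j+1)$-fold convolution power of $\phi$, translated by $R$. We claim that for $0\le j\le n$ there are constants $q_j\ne0$ such that, uniformly in $\eta$,
\begin{equation}\label{claim}
Q_j(t,\eta)=\sigma_j\big(q_j\phi_j(\eta)+o(1)\big)\qquad\text{for }t\in I,\ |t-t_j|\le\sqrt R .
\end{equation}

For $j=0$ this holds with $q_0=1$. Assume it for some $j<n$. Since $\xi_3=\kappa_j(t_j-t)+O(1)$, the function $v_j$ concentrates at $t_j$. With $p_j=\pi q_j/(|k_j|\kappa_j)$,
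\begin{gather*}
\int_{|t-t_j|\le\sqrt R}v_j\,dt=\sigma_j\big(p_j\phi_j+o(1)\big),\qquad\int_{|t-t_j|\ge\sqrt R}|v_j|\,dt=o(\sigma_j),\\
\int_I\la\xi_3\ra|v_j|\,dt\lesssim\sigma_j\log R .
\end{gather*}
By \eqref{QW}, $W_j$ is $o(\sigma_j)$ before this window, $O(\sigma_j)$ inside it, and $-\sigma_j(\alpha_jp_j\phi_j+o(1))$ after it.

Let $\xi'=(k_{j+1},\xi_3')$ be the frequency produced by $f=f^j$ and the mode $(l,\zeta)$ of $a$. The integrand of the transform of $\mathcal Bf$ is
\[
-i\varepsilon\phi(\zeta)E\,\Big[d\,\hat f+\big(l\cdot\hat f_h+(\xi_3'-\xi_3)v_j\big)(l^\perp,0)\Big].
\]
We have $k_{j+1}\cdot l^\perp=d$ and
\[
k_{j+1}\cdot\hat f_h=l\cdot\hat f_h-\xi_3v_j,\qquad l\cdot\hat f_h=-\frac{d}{|k_j|}W_j-\frac{l\cdot k_j}{|k_j|^2}\,\xi_3v_j .
\]
By \eqref{OS}, the source in the equation for $Q_{j+1}$ is therefore the integral in $\zeta$ of
\[
i\varepsilon d\,\phi(\zeta)E\,\Big[(\xi_3')^2v_j-\frac{2d}{|k_j|}\,\xi_3'W_j+O\big(R\la\xi_3\ra|v_j|\big)\Big].
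\]
Put $\Lambda=\beta R/\kappa_j$. Then $\xi_3'=\Lambda+O(\sqrt R)$ in the window around $t_j$, and
\[
\int_{t_j}^{t_{j+1}}\xi_3'\,dt=\frac{\Lambda^2}{2\kappa_{j+1}}+O(R).
\]
Integrating the source in time and using $\varepsilon R^2\sigma_j=\sigma_{j+1}$, we obtain \eqref{claim} for $j+1$ with
\[
q_{j+1}=id\,\frac{\beta^2}{\kappa_j^2}\Big(1+\frac{d\,\alpha_j}{|k_j|\kappa_{j+1}}\Big)p_j .
\]
This is nonzero because $|d\,\alpha_j|/|k_j|\le|l|<\kappa_{j+1}$. The claim is proved.

Every other term of $\mathcal Kg_0$ of type $(1,n)$ has $b\ge1$ backward steps and $n+b$ forward steps. By \eqref{fw} and \eqref{bw} it is $O(\sigma_n(\Theta^2/R)^b)=o(\sigma_n)$. At $t=t_n$ we have $|\xi|=O(1)$ for this type. Hence
\begin{equation}\label{lower}
\big\|\widehat{\mathcal Kg_0}(t_*,k_n,\cdot)\big\|_{L^2(|\eta-R|\le n+1)}\gtrsim\sigma_n=R^{-7}.
\end{equation}

\medskip\noindent\emph{Step 4: nonlinear corrections.}
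Define real fields $u^r=\mathcal KF^r$ for $1\le r\le r_0$ by
\[
F^1=2\operatorname{Re}g_0,\qquad F^r=-\sum_{r'+r''=r}u^{r'}\cdot\nabla u^{r''}\quad(r\ge2).
\]
The field $u^r$ contains only types with $|p|\le r$. Put $Z(t)=R\sigma_0\Theta^{J(t)}$ and $I_t=I\cap[0,t]$. We claim that
\begin{equation}\label{gren}
|u^r|_{I_t}\lesssim R^{4(r-1)}Z(t)^r\qquad\text{for }t\in I .
\end{equation}
For $r=1$ this follows from \eqref{dyson} and $\Theta^4\le R$. For $r\ge2$, cut $I_t$ into $O(1)$ intervals $[s,s']$ with $J(s')-J(s)\le1/r$. By induction and \eqref{Bf},
\[
|F^r|^*_{[s,s']}\lesssim R^2R^{4(r-2)}Z(s')^r\le R^2R^{4(r-2)}\,\Theta Z(s)^r .
\]
By \eqref{dyson}, the response on $[s,t]$ to this piece of the force is larger by a factor at most $CR\,\Theta^3(Z(t)/Z(s))^r$. Since $R^3\Theta^4\le R^4$, this proves \eqref{gren}. As $Z(t_*)=R^{-6}$, we obtain
\begin{equation}\label{ur}
|u^r|_I\lesssim R^{-4-2r}.
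\end{equation}

The field $u=a+\sum_{r\le r_0}u^r$ solves \eqref{NS} on $[0,t_*]$ with the force
\[
g=2\operatorname{Re}g_0-\sum_{r\le r_0}\mathcal B(\mathcal{GB})^{m_0}\mathcal GF^r+\sum_{\substack{r',r''\le r_0\\ r'+r''>r_0}}u^{r'}\cdot\nabla u^{r''}.
\]
Its transform is supported in a set of bounded measure on which $|\xi|\lesssim R$. Hence $\|g\|_{L^1_tH^N}\lesssim R^N|g|_I^*$. We can make each of the three parts of $g$ smaller than any given power of $\nu$. For the first we choose $n$ large, since $\sigma_0=R^{-7-\theta n}$. For the third we choose $r_0$ large, by \eqref{Bf} and \eqref{ur}. For the second we then choose $m_0\ge n$ large, by \eqref{dyson}. Thus $\|g\|_{L^1_tH^N}\le\nu^M$ for small $\nu$.

Finally, the fields $u^r$ with $r\ge2$ are $O(R^{-8})$ by \eqref{ur}. Neither $a$ nor the complex conjugate of $\mathcal Kg_0$ contains the mode $k_n$. So \eqref{lower} gives $\|u^\sharp(t_*)\|_{H^8}\gtrsim R^8R^{-7}\to\infty$. Since $t_*\lesssim R=o(\nu^{-1/3})$, the proof is complete.
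\end{proof}

\end{document}
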